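\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Def}[The]{Definition}
\newtheorem{Obs}[The]{Observation}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\begin{center}
{\Large\bf Generic Partial Hyperbolicity of Projective Manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{1ex}

\noindent{\small{\bf Abstract.} We prove that $\Proj^n$ is Kobayashi hyperbolic in the directions of almost every holomorphic hyperplane distribution of degree at least $\max\{25n,\,D_0\}$, where $D_0$ is an absolute constant. The bound is optimal up to a constant factor. More generally, on any projective manifold, almost every invariant algebraic differential equation of given order and weight and of large degree has no non-constant entire solution. This extends the measure-theoretic form of Kobayashi's conjecture from equations of order zero to equations of every order. The proof combines a volume estimate for spaces of approximate polynomial solutions, a statement on linear syzygies and a curvature inequality along Ahlfors currents.}

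\section{Introduction}\label{section:Introduction}

Kasuya and Popovici studied in [KP23] compact complex manifolds $X$ that are hyperbolic in the directions of a subbundle $E\subset T^{1,\,0}X$. They rule out $E$-horizontal entire maps of moderate growth, and in their examples this is achieved by special metrics. They point out that it is difficult to exclude such maps in any other way. In this paper we show that, for holomorphic distributions with singularities allowed, partial hyperbolicity is the {\bf typical} behaviour in large degree. No special metric is used and no growth condition is imposed.

A twisted $1$-form $\alpha\in H^0(\Proj^n,\,\Omega^1(D))$ defines a hyperplane distribution $E=\ker\alpha$ away from its zeros. We call $D$ the degree of $\alpha$. A holomorphic map $f$ is {\it $E$-horizontal} if $f^\star\alpha=0$; it is allowed to pass through the zeros of $\alpha$. When $n\geq 3$ and $\alpha$ is general of degree $D\geq 2$, the distribution is not integrable, and the horizontal germs of curves depend on $n-1$ arbitrary functions.

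\begin{The}\label{The:Pfaff} There is an absolute constant $D_0$ with the following property. Let $n\geq 2$ and $D\geq\max\{25n,\,D_0\}$. The forms $\alpha\in H^0(\Proj^n,\,\Omega^1(D))$ for which every holomorphic map $f:\C\longrightarrow\Proj^n$ with $f^\star\alpha=0$ is constant make up a {\bf dense open set of full Lebesgue measure}.
\end{The}

For these $\alpha$, every $E$-horizontal map $\C^p\longrightarrow\Proj^n$ is constant, whatever $p$ and whatever its growth. If $D\leq 2n-1$, every $\alpha$ has a horizontal line (Observation \ref{Obs:lines}), so the linear dependence on $n$ is the correct one. Pulling back by a finite morphism $X\longrightarrow\Proj^n$ gives a hyperbolic distribution on every projective $n$-fold $X$, defined by a form with values in $L^D$, for any ample and globally generated $L$.

The phenomenon is not confined to linear equations of the first order. Let $E_{k,\,m}\Omega_X$ be Demailly's bundle of invariant jet differentials of order $k$ and weight $m$ ([Dem97a]). For instance, $E_{1,\,m}\Omega_X=S^m\Omega^1_X$.

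\begin{The}\label{The:all-orders} Let $X$ be a projective manifold with a very ample line bundle $L$ and let $k,m\geq 1$. For all large $D$, the sections $P\in H^0(X,\,E_{k,\,m}\Omega_X\otimes L^D)$ such that the differential equation $$P(f,\,f',\dots,\,f^{(k)})=0$$ has {\bf no non-constant entire solution} make up a dense open set of full Lebesgue measure.
\end{The}

Both results follow from Theorem \ref{The:main}, which concerns a general linear system of differential equations. We do not show that the exceptional set is algebraic, we do not compute $D_0$, and the constant $25$ is presumably far from the truth.

The proof has three parts. In $\S$\ref{section:discs} we suppose that a set of equations of positive measure has entire solutions. We replace these solutions by polynomial approximations, which form an algebraic variety of controlled degree. Comparing volumes yields large discs that follow the equation, to first order and at small cost, in all but $O(n\log D)$ directions of the parameter space. In $\S$\ref{section:syzygies} we show that the missing directions have little effect on the syzygies of the parameter space, except along subvarieties with a small linear span. In $\S$\ref{section:curvature} we derive a contradiction from a curvature inequality. The exceptional subvarieties are handled by induction on the dimension of the span and by Duval's theorem on Ahlfors currents.

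\vspace{2ex}

{\bf Relation to earlier work.}

\vspace{1ex}

$\bullet$\, Equations of order zero define hypersurfaces. Kobayashi's conjecture that general hypersurfaces of large degree are hyperbolic was proved by Siu [Siu15] and Brotbek [Brt17], and with a polynomial bound by B\'erczi and Kirwan [BK24]. The recent preprint [KHC26] proves the hyperbolicity of almost every hypersurface with sharp linear degree bounds. In order zero it is stronger than what our estimates would give. It is the closest precedent for our statements. These results do not apply to a general Pfaff equation: its solutions are not confined to hypersurfaces of $\Proj^n$, and the hypersurface that it defines in the projectivised tangent bundle is covered by lines when $n\geq 3$.

\vspace{1ex}

$\bullet$\, For foliations by curves, and so for $n=2$ in Theorem \ref{The:Pfaff}, generic hyperbolicity of the leaves is due to Lins Neto [LN94] and Glutsyuk [Glu96], with better bounds. In higher rank, Demailly [Dem11] showed that positivity of $\det E^\star$ forces horizontal entire curves to satisfy further differential equations, and Forstneri\v{c} [For17] constructed transcendental hyperbolic contact structures on $\C^{2n+1}$. We know of no earlier generic hyperbolicity theorem for non-integrable distributions.

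\vspace{1ex}

$\bullet$\, Hyperbolicity in all directions forces $K_X$ to be ample ([OAI26], [QT26]). Theorem \ref{The:Pfaff} shows that hyperbolicity along a singular holomorphic hyperplane distribution is compatible with $-K_X$ being ample.

\vspace{1ex}

$\bullet$\, Turning syzygies of the parameter space into vector fields is the variational method of Clemens [Cle86], Ein [Ein88] and Voisin [Voi96]. Bounding near-critical values by algebraic complexity is an idea of Yomdin [Yom83]. In $\S$\ref{section:syzygies} we use an argument of Flanders [Fla62] and a form of Green's restriction theorem [Gre89].

\section{Linear systems of differential equations}\label{section:systems}

\subsection{Notation and main statement}

Let $S_d$ be the space of forms of degree $d$ on $\C^{n+1}$ and let $\Delta_t$ be the disc of radius $t$ centred at $0$. Put $dd^c=(i/\pi)\,\partial\bar\partial$ and $\omega=dd^c\log\|x\|$. The mean value on the circle $|z|=t$ is denoted by $\av_t$. For a holomorphic map $p:\overline\Delta_\rho\longrightarrow\C^{n+1}\setminus\{0\}$, we put $|p'|=\|p\wedge p'\|/\|p\|^2$. We write $A_p(t)$ and $L_p(t)$ for the $\omega$-area of $p(\Delta_t)$ and the length of its boundary, and
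$$T_p=\int\limits_0^\rho A_p(t)\,\frac{dt}{t}=\av_\rho\log\|p\|-\log\|p(0)\|.$$

A section $Q$ of $E_{k,\,m}\Omega_{\Proj^n}\otimes\Oc(\mu)$ is a polynomial $Q(p)$ in $p,p',\dots,p^{(k)}$, homogeneous of degree $\mu$, such that
$$Q(gp)=g^\mu\,Q(p)\qquad\mbox{and}\qquad Q(p\circ\varphi)=(\varphi')^m\,Q(p)\circ\varphi$$
for all holomorphic functions $g$ and $\varphi$. We call $Q$ {\bf hyperbolic} if $Q(f)=0$ has no non-constant entire solution in $\Proj^n$.

By Brody's lemma [Bro78], a non-constant entire solution yields another one with $|f'|\leq 1=|f'(0)|$, contained in any linear subspace that contains the first. Such normalised curves form a compact family. Hence hyperbolicity is an open condition on $Q$.

\begin{The}\label{The:main} For every $\mu\geq 1$ there is a constant $d_0(\mu)$ with the following property. Let $n\geq 2$, $N\geq n+1$, and let $Q_1,\dots,Q_N$ be sections of $E_{k,\,m}\Omega_{\Proj^n}\otimes\Oc(\mu)$ such that, for some $C$ and all germs $p$,
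\begin{equation}\label{eqn:domination}|p'|^m\,\|p\|^\mu\leq C\,\max_j|Q_j(p)|.\end{equation}
Put $r=N+2n+1$. If $d\geq\max\{(2\mu+2)\,r,\ d_0(\mu)\}$, then $P_F=\sum_jF_jQ_j$ is {\bf hyperbolic for almost every} $F\in B:=S_d^N$.
\end{The}

\subsection{Consequences}

\noindent{\it Proof of Theorem \ref{The:Pfaff}.} Take $\mu=2$, $N=2n-1$ and
$$Q_l=\sum\limits_{i<j,\ i+j=l}(x_i\,dx_j-x_j\,dx_i),\qquad 1\leq l\leq 2n-1.$$
If a plane has an echelon basis with leading indices $i_0<j_0$, exactly one term of $Q_{i_0+j_0}$ is non-zero on it. So the $Q_l$ generate $\Omega^1(2)$ and (\ref{eqn:domination}) holds. Here $r=4n$, so Theorem \ref{The:main} applies with $d=D-2$.

It remains to see that $B\longrightarrow H^0(\Omega^1(d+2))$ is onto. In the Buchsbaum--Rim resolution of $\Oc^N\longrightarrow\Omega^1(2)$ ([Laz04, Appendix B]), twisted by $\Oc(d)$, the $i$-th term before $\Oc(d)^N$ is a sum of copies of
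$$S^{i-1}\big(T_{\Proj^n}(-1)\big)\otimes\Oc(d-i-n+2).$$
Symmetric powers of $T_{\Proj^n}(-1)$ are $0$-regular. So the $H^i$ of this term vanishes for $d\geq n-2$, which gives the surjectivity. \hfill $\Box$

\vspace{2ex}

\noindent{\it Proof of Theorem \ref{The:all-orders}.} Embed $X$ in some $\Proj^n$, $n\geq 2$, by $L$. For large $D$, every $P$ is the restriction of a jet differential on $\Proj^n$, so we may assume $X=\Proj^n$. Choose $\mu\geq 2m$ so large that $E_{k,\,m}\Omega_{\Proj^n}\otimes\Oc(\mu)$ is $0$-regular, and let $(Q_j)$ be a basis of its sections. Then $F\mapsto P_F$ is onto for every $d$. Condition (\ref{eqn:domination}) holds because every $x_l^{\mu-2m}(x_i\,dx_j-x_j\,dx_i)^m$ is a combination of the $Q_j$. Theorem \ref{The:main} applies. \hfill $\Box$

\begin{Obs}\label{Obs:lines} If $2\leq D\leq 2n-1$, every $\alpha\in H^0(\Proj^n,\,\Omega^1(D))$ has a horizontal line.
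\end{Obs}

\noindent{\it Proof.} Restricting $\alpha$ to lines gives a section of $S^{D-2}\mathcal S^\star\otimes\det\mathcal S^\star$ on the Grassmannian of lines, where $\mathcal S$ is the tautological bundle. This bundle is ample of rank $D-1\leq 2n-2$. Its top Chern class is non-zero by the Bloch--Gieseker theorem ([Laz04, \S8.2]), so the section has a zero. \hfill $\Box$

\vspace{2ex}

From now on we work in the setting of Theorem \ref{The:main}. For $0\leq a\leq n$, let $\Ec_a\subset B$ be the set of those $F$ for which $P_F$ has a non-constant entire solution contained in a linear subspace of dimension $a$. These sets are closed and $\Ec_0=\emptyset$. We will prove by induction on $a$ that they have measure zero.

\section{Discs that deform with the equation}\label{section:discs}

Put $q=N+n+1$, so that $r=n+q$. To a disc $p$ we attach
$$v=v(p)=\big(Q_1(p),\dots,Q_N(p),\,p_0^\mu,\dots,p_n^\mu\big)\in\C^q.$$
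The last $n+1$ coordinates ensure that $\|v\|\geq c\,\|p\|^\mu$, even at critical points of $p$. For $G\in S_d^q$ we write $G(x,\,v)=\sum_jv_jG_j(x)$. We regard $B$ as the subspace of $S_d^q$ where the last $n+1$ components vanish. Thus $P_F(p)=F(p,\,v(p))$.

\begin{Def}\label{Def:deformable} Let $F\in B$ and let $W_0\subset B$ be a subspace. An {\bf $(F,\,W_0)$-deformable sequence} consists of a radius $\rho<1$, numbers $\eta_\nu\to 0$ and holomorphic maps
$$p_\nu:\overline\Delta_\rho\longrightarrow\C^{n+1}\setminus\{0\},\qquad\sigma_\nu=(s_\nu,\,w_\nu):\overline\Delta_\rho\longrightarrow\Hom(W_0,\,\C^{n+1}\oplus\C^q)$$
such that $T_{p_\nu}\to+\infty$ and the following hold. We omit $\nu$, put $|\sigma(G)|=\|s(G)\|/\|p\|+\|w(G)\|/\|v\|$ and write $|\sigma|$ for the associated operator norm.

\vspace{1ex}

(a)\, $|F(p,\,v)|\leq\eta\,\|p\|^d\|v\|$;

\vspace{1ex}

(b)\, $|dF_{(p,\,v)}(\sigma(G))+G(p,\,v)|\leq\eta\,\|p\|^d\|v\|\,\big(\|G\|+|\sigma(G)|\big)$ for all $G\in W_0$;

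\vspace{1ex}

(c)\, $\av_\rho\log^+|\sigma|\leq T_p/10$ and $T_v\leq(\mu+1/10)\,T_p$;

\vspace{1ex}

(d)\, $\int_0^\rho L_p(t)\,dt/t=o(T_p)$.
\end{Def}

\begin{Prop}\label{Prop:deformable} There is a constant $C(\mu)$ such that the following holds with $\beta=\lceil C(\mu)\log d\rceil$. If every neighbourhood of $F$ meets $\Ec_a$ in a set of positive measure, there are a subspace $W_0\subset B$ of {\bf codimension at most $\beta a$} and an $(F,\,W_0)$-deformable sequence.
\end{Prop}

\subsection{Three lemmas}

\begin{Lem}\label{Lem:discs} Let $f:\C\longrightarrow\Proj^n$ be non-constant with $|f'|\leq 1$. There are arbitrarily large numbers $T$ for which some affine reparametrisation of $f$ has a lift $\tilde f:\Delta_1\longrightarrow\C^{n+1}$ satisfying
$$\|\tilde f(0)\|=e^{-T},\qquad e^{-16T}\leq\|\tilde f\|\leq 1,\qquad\av_t\log\|\tilde f\|\geq-48(1-t)\,T\quad\mbox{for}\ \ 1/2\leq t<1.$$
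\end{Lem}

\noindent{\it Proof.} Let $T(z,\,R)$ be the characteristic of $f$ on the disc of centre $z$ and radius $R$, and let $T^\star(R)=\sup_zT(z,\,R)$. This function tends to infinity and is $O(R^2)$. So $T^\star(2R)\leq 8\,T^\star(R)$ for arbitrarily large $R$. Choose $z_0$ with $T:=T(z_0,\,R)\geq T^\star(R)/2$ and lift $f(z_0+Rz)$ so that $\|\tilde f\|=1$ on the unit circle.

Then $-\log\|\tilde f\|$ is the Green potential of $\tilde f^\star\omega$. The Green function of $\Delta_1$ is at most $\log(2/|z-\zeta|)$, so this potential is at most $T^\star(2R)\leq 16T$. Moreover $A_{\tilde f}(1)\leq 16T/\log 2$ and $-\av_t\log\|\tilde f\|\leq A_{\tilde f}(1)\log(1/t)$, which gives the last estimate. \hfill $\Box$

\begin{Lem}\label{Lem:degree} Let $\Gamma:\C^M\times\C^{M'}\longrightarrow\C^{M''}$, with $M''\geq M$, be a polynomial map of degree $\leq\delta$ in the first group of variables and $\leq 1$ in the second. Its graph has degree at most $\binom{M''}{M}(\delta+1)^M$.
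\end{Lem}

\noindent{\it Proof.} A general affine subspace of dimension $M''$ can be parametrised by $(y,\,t)\in\C^M\times\C^{M''-M}$, where $y$ is the first group of variables. On it, the graph is cut out by $M''$ equations of bidegree at most $(\delta+1,\,1)$ in $(y,\,t)$. Apply B\'ezout's theorem on $\Proj^M\times\Proj^{M''-M}$. \hfill $\Box$

\begin{Lem}\label{Lem:volume} Let $\Zc$ be a closed connected algebraic submanifold of a Hermitian vector space, of dimension $h$. Let $\pr$ be an orthogonal projection onto $\C^b$ that is a submersion on $\Zc$. Let $\Ec$ be a measurable subset of $\pr(\Zc\cap\{\|\cdot\|\leq R_0\})$ with $|\Ec|>0$, and put $R=(h+1)R_0$.

There is a point of $\Zc\cap\pr^{-1}(\Ec)$, of norm at most $R$, at which $d\pr_{|\Zc}$ has a right inverse whose singular values are all $\geq 1$ and have product at most
$$\big(8\,(\pi R^2)^b\,\deg\Zc\,/\,|\Ec|\big)^{1/2}.$$
\end{Lem}

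\noindent{\it Proof.} Put $c_h=\pi^h/h!$. In the ball of radius $R$, the manifold $\Zc$ has volume at most $c_hR^{2h}\deg\Zc$. By Lelong's inequality, each fibre over $\Ec$ has volume at least $c_{h-b}(R-R_0)^{2(h-b)}$ in this ball. We have $c_{h-b}/c_h\geq\pi^{-b}$ and $(1-R_0/R)^{2h}\geq 1/8$.

By the coarea formula, at some point of the ball lying over $\Ec$, the product of the squared singular values of $d\pr_{|\Zc}$ is at least $|\Ec|/(8(\pi R^2)^b\deg\Zc)$. These singular values are $\leq 1$. Take the right inverse of minimal norm. \hfill $\Box$

\subsection{Proof of Proposition \ref{Prop:deformable}}

Let $\varepsilon\leq 1/10$ be a constant depending only on $\mu$, to be fixed in Step 4. Put $\rho=1-2\varepsilon$ and $J=\lceil 1/\varepsilon\rceil$, and let $z_1,\dots,z_J$ be equally spaced points on the circle of radius $1-3\varepsilon$. Fix a ball $U\subset B$ centred at $F$. For a large integer $\tau$, put
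$$\lambda=100(\mu+1),\qquad\ell=\lceil\lambda\tau/\varepsilon\rceil.$$
We write $u\lesssim u'$ if $u\leq\tau^Ku'$ for large $\tau$, where $K$ may depend on all the fixed data, but not on $\tau$ or on the disc under consideration.

\vspace{1ex}

$\bullet$ {\it Step 1. Polynomial approximation.} Let $F'\in U\cap\Ec_a$. For infinitely many $\tau$, Lemma \ref{Lem:discs} gives a solution $\tilde f$ of $P_{F'}=0$, with values in an $(a+1)$-dimensional vector subspace and with $\tau\leq T<\tau+1$. After a rotation, the mean of the numbers $-\log\|\tilde f(z_j)\|$ is at most $144\,\varepsilon T$.

Let $p$ be the Taylor polynomial of $\tilde f$ of degree $\ell$. We can write $p=Ay$, where $A:\C^{a+1}\longrightarrow\C^{n+1}$ is an isometry and $y$ is a polynomial of degree $\leq\ell$. On $\overline\Delta_{1-\varepsilon}$, the difference $\tilde f-p$ and its first $k$ derivatives are $\lesssim e^{-\lambda\tau}$.

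The corona theorem with bounds ([Gar07, Chapter VIII]) states that if $\delta\leq\|\tilde f\|\leq 1$ on $\Delta_1$, there is a holomorphic covector $\gamma^0$ with $\gamma^0(\tilde f)=1$ and $\|\gamma^0\|\leq C_n\delta^{-4}$. So $\hat\gamma=\gamma^0/\gamma^0(p)$ is holomorphic on $\overline\Delta_{1-\varepsilon}$ and satisfies $\hat\gamma(p)=1$ and $\|\hat\gamma\|\lesssim e^{64\tau}$. Define a form $\hat E(z)\in S_{d+\mu}$, depending holomorphically on $z$, by
$$\hat E(x)=\hat\gamma(x)^\mu\sum\limits_j\Big(F'_j(x)\,Q_j(p)-F'_j\big(x+\hat\gamma(x)\,(\tilde f-p)\big)\,Q_j(\tilde f)\Big).$$
Then $\hat E(p)=P_{F'}(p)$ and $\|\hat E\|\lesssim e^{64(\mu+1)\tau-\lambda\tau}\leq e^{-\tau}$.

Let $E$ and $\gamma$ be the Taylor polynomials of $\hat E$ and $\hat\gamma$ of degree $d\ell$, and put
$$H=P_{F'}(p)-E(p).$$
On $\overline\Delta_\rho$ we have $|H|\lesssim e^{-\lambda d\tau}$ and $|\gamma(p)-1|\lesssim e^{-\tau}$.

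Finally, put $b_j=\lceil-\log\|p(z_j)\|\rceil$. These are integers in $[0,\,17\tau]$ whose mean is at most $150\,\varepsilon\tau$. Choose covectors $\gamma_j$ with $\gamma_j(p(z_j))=1$ and $\|\gamma_j\|\leq e^{b_j}$.

\vspace{1ex}

$\bullet$ {\it Step 2. The algebraic model.} Fix $\tau$ and a tuple $(b_j)$ as above. Now regard $F',A,y,E,\gamma,\gamma_j$ as free variables, subject only to the above bounds on degrees in $z$, and put $p=Ay$. Let $\Zc$ be the graph of the polynomial map
\begin{eqnarray*}& & \big(F'-F,\ A,\ y,\ e^\tau E,\ e^{-64\tau}\gamma,\ (e^{-b_j}\gamma_j)_j\big)\\
& \longmapsto & \big(e^\tau p(0),\ e^{\lambda d\tau}H,\ e^\tau(\gamma(p)-1),\ (e^\tau(\gamma_j(p(z_j))-1))_j\big).\end{eqnarray*}
Polynomials in $z$ carry the $L^2$ norm of the circle $|z|=\rho$. It is comparable to the sup norm on $\overline\Delta_\rho$ up to a power of $\tau$. Step 1 produces points of $\Zc$ of norm $\lesssim 1$, and $\dim\Zc\lesssim 1$.

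For large $\tau$, the pair $(A,\,y)$ accounts for $M$ variables, where $\ell\leq M\leq(a+2)\ell$. The map has degree at most $4d$ in these variables and at most $1$ in the others. Viewing $H$ as a polynomial of degree $\leq 3d\ell$, the target has dimension $M''$ with $M\leq 3d\ell\leq M''\leq 6d\ell$. By Lemma \ref{Lem:degree}, $\deg\Zc\leq(30\,e\,d^2)^M$. For a suitable $C(\mu)$, this gives
\begin{equation}\label{eqn:degree}\deg\Zc\leq e^{\varepsilon\tau\beta a}.\end{equation}

\vspace{1ex}

$\bullet$ {\it Step 3. Choice of a point.} Every $F'\in U\cap\Ec_a$ occurs in Step 1 for infinitely many $\tau$, and there are $\lesssim 1$ tuples $(b_j)$ for each $\tau$. By the Borel--Cantelli lemma, for infinitely many $\tau$ there is a tuple for which the points of $\Zc$ of norm $\lesssim 1$ project onto a subset of $U$ of measure $\gtrsim 1$.

Apply Lemma \ref{Lem:volume} to the projection onto the first coordinate. We get a point of $\Zc$ of norm $\lesssim 1$, with $F'\in U$, and a right inverse whose singular values have product $\lesssim(\deg\Zc)^{1/2}$. By (\ref{eqn:degree}), all but the $\beta a$ largest are $\lesssim e^{\varepsilon\tau}$. So there is a subspace $W'\subset B$ of codimension $\leq\beta a$ on which each unit vector $G$ lifts, linearly in $G$, to a tangent vector to $\Zc$ of norm $\lesssim e^{\varepsilon\tau}$.

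From now on, $p,E,\dots$ refer to this point of $\Zc$. Dots denote the components of the tangent vector, and $\sigma(G)=(s,\,w)=(\dot p,\,\dot v)$. On $\overline\Delta_\rho$ we have
\begin{eqnarray*}& & e^{-64\tau}\lesssim\|p\|\lesssim 1,\qquad\|v\|\lesssim 1,\qquad\|p(0)\|\lesssim e^{-\tau},\qquad\|p(z_j)\|\gtrsim e^{-b_j},\\
& & \|s\|+\|w\|\lesssim e^{\varepsilon\tau},\qquad\|E\|+\|\dot E\|\lesssim e^{-\tau/2},\qquad|H|+|\dot H|\lesssim e^{-\tau}\|p\|^{d+\mu}.\end{eqnarray*}
The lower bounds come from $\gamma$ and the $\gamma_j$. The last estimate uses $\lambda d-2\geq 64(d+\mu)$. Now
$$H=F'(p,\,v)-E(p),\qquad\dot H=G(p,\,v)+dF'_{(p,\,v)}(s,\,w)-\dot E(p)-dE_p(s).$$
Since $\|p\|^\mu\leq C\|v\|$, conditions (a) and (b) of Definition \ref{Def:deformable} hold on $W'$ with $\eta\leq C\operatorname{diam}U+e^{-\tau/3}$.

\vspace{1ex}

$\bullet$ {\it Step 4. Boundary estimates.} Choose $K$ such that $u=K\log\tau-\log\|p\|\geq 0$. This function is superharmonic, so its Poisson integral $\tilde u$ on $\Delta_\rho$ satisfies $0\leq\tilde u\leq u$. The circle of radius $1-3\varepsilon$ lies at distance $\varepsilon$ from $\partial\Delta_\rho$, and each of its points is within $\pi\varepsilon$ of some $z_j$. Harnack's inequality gives, for large $\tau$,
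$$\av_\rho u=\av_{1-3\varepsilon}\tilde u\leq\frac{C}{J}\sum\limits_ju(z_j)\leq C_1\varepsilon\tau,$$
where $C_1$ is absolute. Up to terms $O(\log\tau)$, we deduce
$$(1-C_1\varepsilon)\,\tau\leq T_p\leq 64\tau,\qquad T_v\leq\mu T_p+\mu C_1\varepsilon\tau,\qquad\av_\rho\log^+|\sigma|\leq(1+\mu C_1)\,\varepsilon\tau.$$
The choice $\varepsilon=1/(40\mu(C_1+1))$ gives $T_p\geq\tau/2$ and (c).

To prove (d), put $t_0=e^{-65\tau}$. Since $|p'|\lesssim e^{64\tau}$, the interval $(0,\,t_0)$ contributes $O(1)$. Moreover $L_p(t)^2\leq Ct\,A_p'(t)$ and $A_p\leq\ell$. The Cauchy--Schwarz inequality gives
$$\int\limits_{t_0}^\rho L_p\,\frac{dt}{t}\leq C\bigg(\int\limits_{t_0}^\rho\frac{A_p'}{1+A_p}\,dt\bigg)^{1/2}\bigg(\int\limits_{t_0}^\rho(1+A_p)\,\frac{dt}{t}\bigg)^{1/2}=O\big(\sqrt{\tau\log\tau}\big).$$

Finally, let $U$ shrink to $F$, taking $\tau$ large enough each time. Along a subsequence, the spaces $W'$ converge to some $W_0$. Compose the maps $\sigma$ with isometries $W_0\longrightarrow W'$ that converge to the inclusion of $W_0$ in $B$. This changes $\eta$ by $o(1)$ and completes the proof. \hfill $\Box$

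\section{Syzygies of a subspace of small codimension}\label{section:syzygies}

Put $R_e=S_e^N$. Let $W_1\subset R_d$ be a subspace that generates $\Oc(d)^N$, and let $M'$ be the kernel of $W_1\otimes\Oc\longrightarrow\Oc(d)^N$. Its fibre is $M'_x=\{G\in W_1\,\mid\,G(x)=0\}$, and the sections of $M'(j)$ are the syzygies of degree $j$ of $W_1$.

\begin{Prop}\label{Prop:syzygies} Let $a,\beta\geq 1$ be integers. Suppose that $W_1$ has codimension at most $\beta a$ and that $d\geq\max\{n,\,160\beta^3\}$. Let $Y\subset\Proj^n$ be an irreducible subvariety whose linear span has dimension at least $a$. At a general point $x\in Y$:

\vspace{1ex}

(i)\, $M'(2\beta)$ is generated by its global sections;

\vspace{1ex}

(ii)\, the global sections of $M'(1)$ span a subspace of $M'_x$ of codimension at most $33\beta^2$.
\end{Prop}

For $\theta\in R_e^\star$ and $H\in S_j$, define $\theta H\in R_{e-j}^\star$ by $(\theta H)(G)=\theta(HG)$. The next lemma is a weak form of Green's restriction theorem [Gre89]. It holds in any number of variables.

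\begin{Lem}\label{Lem:Green} If $U\subset R_e^\star$ has dimension $u\leq e^2/2$, the kernel of a general linear form on $U$ has dimension at most $2u/e$.
\end{Lem}

\noindent{\it Proof.} Let $\lambda$ be a linear form of maximal rank on an arbitrary subspace $U$, and let $U_i$ be the kernel of $\lambda^i$ on $U$. Take $\theta\in U_1$ and a linear form $\lambda'$. Since the rank is locally constant, there is a series $\theta+\theta_1t+\theta_2t^2+\cdots$ in $U$ that is killed by $\lambda+t\lambda'$. Comparing coefficients gives $\theta\lambda'^{\,i}=\pm\theta_i\lambda^i$ and $\theta_i\in U_{i+1}$. The powers $\lambda'^{\,i}$ span $S_i$, so $U_1S_i\subset U_{i+1}\lambda^i$. The latter space has dimension $\dim U_{i+1}-\dim U_i$. Hence
$$u\geq\sum\limits_{i=0}^e\dim(U_1S_i).$$
If $U_1\neq 0$, no term vanishes and $u\geq e+1$. So a general linear form is injective on any subspace of $R_e^\star$ of dimension $\leq e$. Applying this fact $i$ times gives $\dim(U_1S_i)\geq\min\{\dim U_1,\,e-i+1\}$.

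Summing over $i$, we see that $\dim U_1>e+1$ would force $u>e^2/2$. Otherwise we get $u\geq(e/2)\dim U_1$. \hfill $\Box$

\vspace{2ex}

\noindent{\it Proof of Proposition \ref{Prop:syzygies}.} Let $\Ac=W_1^\perp\subset R_d^\star$, so that $\dim\Ac\leq\beta a$. The coordinate ring of $Y$ is a domain, so its Hilbert function satisfies $h_Y(i+j)\geq h_Y(i)+h_Y(j)-1$. In particular $h_Y(j)\geq aj+1$.

\vspace{1ex}

(i)\, Each $\varrho\in(S_\beta W_1)^\perp$ defines a linear map $S_\beta\longrightarrow\Ac$, $H\mapsto\varrho H$. Choose $\varrho_0$ for which this map has maximal rank. Since $h_Y(\beta)>\beta a$, there is $H\in S_\beta$, not vanishing on $Y$, with $\varrho_0H=0$.

For any $\varrho$, we have $\varrho H\in\varrho_0S_\beta$, since otherwise $\varrho_0+t\varrho$ would have larger rank for small $t\neq 0$. Therefore $\varrho H^2=0$. This means that $H^2R_{d-\beta}\subset S_\beta W_1$.

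Let $H(x)\neq 0$ and $G\in M'_x$. Write $G$ as a sum of multiples of linear forms vanishing at $x$. We obtain $H^2G=\sum_iH_iG_i$ with $G_i\in W_1$, $H_i\in S_{2\beta}$ and $H_i(x)=0$. The syzygy $H^2\otimes G-\sum_iH_i\otimes G_i$ has value $H(x)^2G$ at $x$.

\vspace{1ex}

(ii)\, Let $c(x)$ be the codimension in question and $c$ its value at a general point of $Y$. Let $\Phi_x\subset R_d^\star$ be the annihilator of the values at $x$ of the linear syzygies. Then $\dim\Phi_x=\dim\Ac+N+c(x)$.

A functional $\phi$ lies in $\Phi_x$ if and only if the map $\lambda\otimes G\mapsto\lambda(x)\,\phi(G)$ on $S_1\otimes W_1$ factors through $R_{d+1}$. Equivalently, there is $\varrho_\phi\in R_{d+1}^\star$ such that
\begin{equation}\label{eqn:rho}\varrho_\phi\lambda\equiv\lambda(x)\,\phi\ \ \mbox{mod}\ \Ac\qquad\mbox{for all}\ \lambda\in S_1.\end{equation}
Computing $\varrho_\phi\lambda\lambda'$ in two ways gives
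\begin{equation}\label{eqn:pencil}\phi\,\big(\lambda(x)\lambda'-\lambda'(x)\lambda\big)\in\Ac\lambda+\Ac\lambda'.\end{equation}

The {\it order} at $x$ of a functional is the least $i$ such that it kills all forms vanishing to order $i+1$ at $x$. The functionals of order $0$ make up an $N$-dimensional subspace of $\Phi_x$. Let $\Phi'_x$ be the quotient. Put $j=\lfloor d/(2\beta+1)\rfloor$. Our hypotheses give $j\geq d/(4\beta)\geq 4$ and $j^2/2\geq 4\beta a+1$.

\vspace{1ex}

$\bullet$ {\it For general $x\in Y$, no element of $\Phi_x$ has order in $[1,\,j-1]$.} Otherwise such elements $\phi_i$ exist at $2\beta a+1$ points $x_i$ that impose independent conditions on $S_{2\beta}$, because $h_Y(2\beta)\geq 2\beta a+1$. For general $\lambda$ and $\lambda'$, the functionals
$$\theta_i=\phi_i\,\big(\lambda(x_i)\lambda'-\lambda'(x_i)\lambda\big)$$
are non-zero and have order $<j$ at $x_i$. Choose $H_i\in S_{2\beta}$ non-zero at $x_i$ and zero at the other points. The space $H_i^jR_{d-1-2\beta j}$ is killed by $\theta_{i'}$ for $i'\neq i$. It is not killed by $\theta_i$, since $d-1-2\beta j\geq j-1$. So the $\theta_i$ are linearly independent. By (\ref{eqn:pencil}) they lie in a space of dimension $\leq 2\beta a$, a contradiction.

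\vspace{1ex}

$\bullet$ {\it For general $x\in Y$ and general $\lambda$ vanishing at $x$, the kernel of $\lambda$ on $\Phi'_x$ has dimension at most $8\beta a/j$.} Take $x=(1,0,\dots,0)$ and let $U\subset\Phi'_x$ have dimension $u\leq j^2/2$. Filter $U$ by the order. The $i$-th graded piece consists of functionals on $N$-tuples of forms of degree $i$ in $x_1,\dots,x_n$, and it vanishes for $i<j$. Lemma \ref{Lem:Green}, applied to each piece, bounds the dimension of the kernel of $\lambda$ on $U$ by $2u/j\leq u/2$.

By (\ref{eqn:pencil}), the image has dimension $\leq 2\beta a$. So $u\leq 4\beta a$. Since $j^2/2\geq 4\beta a+1$, it follows that $\dim\Phi'_x\leq 4\beta a$, and we may take $U=\Phi'_x$.

\vspace{1ex}

$\bullet$ {\it The same kernel has dimension at least $c-\beta$.} Choose general points $x_1,\dots,x_a\in Y$ and a general $\lambda$ vanishing at all of them. A general hyperplane section of $Y$ spans a hyperplane in the span of $Y$ ([Har92, Proposition 18.10]). So each $(x_i,\,\lambda)$ is general among the pairs with $x\in Y$ and $\lambda(x)=0$.

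Let $\Phi_i$ be a complement of $\Ac$ in $\Phi_{x_i}$, and choose $\varrho_\phi$ linearly in $\phi\in\Phi_i$. By (\ref{eqn:rho}), the map
$$(\phi_1,\dots,\phi_a)\longmapsto\varrho\lambda,\qquad\mbox{where}\quad\varrho=\sum\limits_i\varrho_{\phi_i},$$
takes values in $\Ac$. Its kernel has dimension $\geq a(N+c)-\beta a$. So the projection of this kernel to some $\Phi_i$ has dimension $\geq N+c-\beta$.

Let $\lambda_i$ be a linear form equal to $1$ at $x_i$ and to $0$ at the other points. For an element of the kernel, $\varrho\lambda_i$ is congruent to $\phi_i$ modulo $\Ac$ and is killed by $\lambda$. Thus the kernel of $\lambda$ on $\Phi_{x_i}$ has dimension $\geq N+c-\beta$, as claimed.

\vspace{1ex}

The last two points give $c\leq\beta+8\beta a/j\leq\beta+32\beta^2a/d\leq 33\beta^2$. \hfill $\Box$

\section{Ahlfors currents and the curvature inequality}\label{section:curvature}

\subsection{Area near a subvariety without entire solutions}

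We use Duval's theorem in the form given by his construction.

\begin{The}\label{The:Duval} ([Duv08]) Let $g_i$ be holomorphic discs in a compact complex manifold with $\mbox{length}(\partial g_i)=o(\mbox{area}(g_i))$. Suppose that the normalised currents of integration converge to a current that charges an analytic set $\Sigma$.

Then $\Sigma$ contains a non-constant entire curve obtained from the $g_i$ by reparametrisation and passage to the limit. In particular, on some non-empty open subset of $\C$, it is a locally uniform limit of maps $g_i\circ\varphi_i$ with $\varphi_i$ holomorphic.
\end{The}

For an open set $U\subset\Proj^n$, let $A_p(t,\,U)$ and $T_p(U)$ be defined like $A_p(t)$ and $T_p$, counting only the area that lies in $U$.

\begin{Lem}\label{Lem:area} Let $(p_\nu)$ come from an $(F,\,W_0)$-deformable sequence, and let $\Sigma\subset\Proj^n$ be an algebraic set that contains no non-constant entire solution of $P_F=0$. For every $\delta>0$, there is a neighbourhood $U$ of $\Sigma$ with $\limsup_\nu T_{p_\nu}(U)/T_{p_\nu}\leq\delta$.
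\end{Lem}

\noindent{\it Proof.} Suppose not, and let $U_i$ shrink to $\Sigma$. By (d), we can extract discs $p$, indexed by $i$, such that
$$\int\limits_0^\rho\Big(A_p(t,\,U_i)-\frac{\delta}{2}\,A_p(t)-i\,L_p(t)\Big)\,\frac{dt}{t}>0.$$
Restrict $p$ to a disc $\Delta_t$ for which the integrand is positive. A subsequence of these restrictions defines an Ahlfors current of mass $1$ that gives mass at least $\delta/2$ to $\Sigma$. Theorem \ref{The:Duval} yields an entire curve $g$ in $\Sigma$.

The maps $\varphi_i$ are bounded, so their derivatives are locally bounded. By (a) and the invariance of the $Q_j$, the maps $\tilde g=p\circ\varphi_i$ satisfy
$$\frac{|P_F(\tilde g)|}{\|\tilde g\|^{d+\mu}}\leq C\eta\,\bigg(|\varphi_i'|^m+\max_j\frac{|Q_j(\tilde g)|}{\|\tilde g\|^\mu}\bigg).$$
So $P_F(g)=0$ on an open set, hence on $\C$. This is a contradiction. \hfill $\Box$

\subsection{The curvature inequality}

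\begin{Prop}\label{Prop:curvature} Let $F\in B\setminus\Ec_{a-1}$ have components without common zeros in $\Proj^n$. Let $W_0\subset B$ have codimension at most $\beta a$, where $d\geq\max\{n,\,160\beta^3\}$. If an $(F,\,W_0)$-deformable sequence exists, then
$$d\leq(2\mu+5/3)\,r+2+66\beta^3.$$
\end{Prop}

\noindent{\it Proof.} We work on $\Pi=\Proj^n\times\Proj^{q-1}$, with coordinates $(x,\,v)$ and Fubini--Study forms $\omega_1,\omega_2$. Write $v=(v^{\rm I},\,v^{\rm II})\in\C^N\times\C^{n+1}$ and put $L=66\beta^3$. The map
$$dF:\Vc=\Oc(1,0)^{n+1}\oplus\Oc(0,1)^q\longrightarrow\Oc(d,\,1)$$
is onto. Its kernel $\Tc$ has rank $r$ and $\det\Tc=\Oc(n+1-d,\,q-1)$.

\vspace{1ex}

$\bullet$ {\it Step 1. Adding the linear vector fields.} Put $\fg=\mathfrak{gl}_{n+1}\oplus\mathfrak{gl}_q$ and $W=W_0\oplus\fg$. Define $\iota:W\longrightarrow S_d^q$ and extend $\sigma$ to $W$ by
$$\iota(G,\xi,\zeta)=G+dF_{(x,\,v)}(\xi x,\,\zeta v),\qquad\sigma(G,\xi,\zeta)=\sigma(G)-(\xi p,\,\zeta v).$$
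Condition (b) persists on $W$, with $\iota(G)$ in place of $G$ and a constant multiple of $\eta$.

Let $\mathcal F\subset S_d$ be the span of the $F_l$. Then $\iota(W)=W_1\oplus\mathcal F^{n+1}$, where $W_1\subset B$ contains $W_0$ and $\mathcal F^N$. Let $\Sigma\subset\Proj^n$ be the algebraic set where (i) or (ii) of Proposition \ref{Prop:syzygies} fails for $W_1$. Each of its components spans a linear space of dimension $<a$. Since $F\notin\Ec_{a-1}$, Lemma \ref{Lem:area} applies to $\Sigma$.

\vspace{1ex}

$\bullet$ {\it Step 2. Sections.} Let $M$ be the kernel of the surjection $W\otimes\Oc\longrightarrow\Oc(d,\,1)$ defined by $\iota$. It is the direct sum of $\ker\iota\otimes\Oc$ and of the analogous kernel for $\iota(W)$. If $(e_i)$ is the standard basis of $\C^q$, the expressions
\begin{equation}\label{eqn:v-syzygies}F_l\,(v_ie_j-v_je_i),\qquad 1\leq l\leq N,\quad 1\leq i,j\leq q,\end{equation}
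are sections of $M(0,\,1)$. Modulo their values and $\ker\iota$, every element of $M_{(x,\,v)}$ reduces to some $G\in\iota(W)$ with $G(x)=0$ in $\C^q$. Such $G$ form a vector bundle on $\Proj^n$, some twist of which is globally generated. So $\Lambda^rM(K,\,r)$ is globally generated for some integer $K$.

If $v^{\rm I}\neq 0$, we can first use (\ref{eqn:v-syzygies}), with $i\leq N<j$, to remove the last $n+1$ components. We then reduce to $G\in M'_x$. So $\Lambda^rM(r+L,\,r)$ is globally generated outside
$$\Sigma'=\{x\in\Sigma\}\cup\{v^{\rm I}=0\}.$$
Indeed, at such a point $M$ has a basis of values of sections with twists $(0,0)$, $(0,1)$ or $(1,0)$, together with at most $33\beta^2$ values of sections with twist $(2\beta,\,0)$.

\vspace{1ex}

$\bullet$ {\it Step 3. A metric.} Let $\mathcal P$ be the bundle of lines in $\Hom(\Lambda^rM,\,\Lambda^r\Vc)$, and let $\mathcal P_0\subset\mathcal P$ be the compact submanifold of lines in $\Hom(\Lambda^rM,\,\det\Tc)$. For $\theta$ in the tautological line bundle over $\mathcal P_0$, put
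$$\Psi_1(\theta)=\frac{1}{2}\log\sum\limits_i|\theta(u_i)|^2,$$
where $(u_i)$ is a basis of the sections of $\Lambda^rM(r+L,\,r)$. Define $\Psi_2$ in the same way from $\Lambda^rM(K,\,r)$. Then $\Psi_2$ is smooth and $\Psi_1$ is smooth away from $\Sigma'$. Put $\kappa=d-n-1-r-L$; we may assume $\kappa\geq 0$. Evaluated on local holomorphic frames, these functions satisfy
$$dd^c\Psi_1\geq\kappa\,\omega_1-(q+r-1)\,\omega_2,\qquad dd^c\Psi_2\geq-K_0\,\omega_1-(q+r-1)\,\omega_2,$$
for some $K_0\geq 0$. Let $\Psi_0$ be the logarithm of a smooth norm such that $dd^c\Psi_0+K_1(\omega_1+\omega_2)>0$ on $\mathcal P_0$ for some $K_1$.

Fix $\delta>0$ and take $U$ from Lemma \ref{Lem:area}. Let $\chi:\Pi\longrightarrow[0,1]$ be smooth, equal to $1$ near $\Sigma'$ and supported in $\{x\in U\}\cup\{\|v^{\rm I}\|<\|v^{\rm II}\|\}$. For a large constant $b$, the regularised maximum $\Psi_3$ of $\Psi_1$ and $\Psi_2-b$ ([Dem97b, I.5.18]) is smooth and equals $\Psi_1$ wherever $\chi<1$. For small $t>0$, the function $\Psi=(1-t)\Psi_3+t\Psi_0$ then satisfies on $\mathcal P_0$
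\begin{equation}\label{eqn:curvature}dd^c\Psi>\big(\kappa-1-(\kappa+K_0)\,\chi\big)\,\omega_1-(q+r)\,\omega_2.\end{equation}

Extend this metric to the tautological bundle of $\mathcal P$. Add to $\Psi$ a large multiple of a sum of squared moduli of local equations of $\mathcal P_0$, glued by a partition of unity. The complex Hessian of this sum is semi-positive at the points of $\mathcal P_0$, with kernel the tangent space of $\mathcal P_0$. So (\ref{eqn:curvature}) now holds on a neighbourhood of $\mathcal P_0$ in $\mathcal P$.

\vspace{1ex}

$\bullet$ {\it Step 4. The discs lie close to $\mathcal P_0$.} Along the disc $([p],\,[v])$, the map $\sigma$ restricts to a holomorphic homomorphism $M\longrightarrow\Vc$. Let $\Theta=\Lambda^r\sigma$, and write $\sigma=\sigma_1+\sigma_2$ according to $\Vc=\Tc\oplus\Tc^\perp$.

Every vector $y\in\Tc$ equals $\sigma(G)$ for some $G\in M\cap\fg$ with $\|G\|\leq C|y|$. So the $r$ singular values of $\sigma_1$ are at least $1/C$. By (b), we have $|\sigma_2(G)|\leq C\eta\,(\|G\|+|\sigma_1(G)|)$ on $M$. Hence $\sigma_2=\phi\circ\sigma_1+\psi$ with $\|\phi\|,\|\psi\|\leq C\eta$. Since $\Tc^\perp$ has rank one,
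$$|\Theta-\Lambda^r\sigma_1|\leq C\eta\,\big(|\Lambda^r\sigma_1|+|\Lambda^{r-1}\sigma_1|\big)\leq C'\eta\,|\Lambda^r\sigma_1|.$$
So $|\Theta|$ is bounded below by a positive constant. For large $\nu$, the holomorphic disc $[\Theta]$ lies in the region where (\ref{eqn:curvature}) holds.

\vspace{1ex}

$\bullet$ {\it Step 5. Jensen's formula.} The function $\Psi(\Theta)-\log|\Theta|$ is bounded independently of $\nu$. By (c),
$$\av_\rho\Psi(\Theta)-\Psi(\Theta(0))\leq r\,T_p/10+O(1).$$
Where $\|v^{\rm I}\|<\|v^{\rm II}\|$, condition (\ref{eqn:domination}) bounds $|p'|$, so this region contributes $O(1)$ to $T_p$. Jensen's formula and (\ref{eqn:curvature}) therefore bound the same quantity from below by
$$(\kappa-1)\,T_p-(\kappa+K_0)\,T_p(U)-(q+r)\,T_v-O(1).$$
Divide by $T_p$, let $\nu\to+\infty$ and then let $\delta\to 0$; the constant $K_0$ does not depend on $\delta$. Using (c) again, we get
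$$\kappa-1\leq(q+r)(\mu+1/10)+r/10.$$
Since $q\leq r$ and $n\leq r/3$, the stated inequality follows. \hfill $\Box$

\subsection{End of the proof of Theorem \ref{The:main}}

Let $\beta=\lceil C(\mu)\log d\rceil$. Choose $d_0(\mu)$ such that every $d\geq d_0(\mu)$ satisfies
$$d\geq 160\beta^3\qquad\mbox{and}\qquad\frac{d}{6\mu+6}>2+66\beta^3.$$

Suppose that $\Ec_{a-1}$ has measure zero and that $\Ec_a$ does not. Since $N\geq n+1$, the components of almost every $F$ have no common zero. We can therefore choose such an $F$ in $\Ec_a\setminus\Ec_{a-1}$, with every neighbourhood of $F$ meeting $\Ec_a$ in a set of positive measure. Propositions \ref{Prop:deformable} and \ref{Prop:curvature} give
$$d-(2\mu+5/3)\,r\leq 2+66\beta^3.$$
Since $d\geq(2\mu+2)\,r$, the left-hand side is at least $d/(6\mu+6)$. This is a contradiction. By induction on $a$, the set $\Ec_n$ has measure zero. \hfill $\Box$

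\vspace{3ex}

\noindent{\bf References.}

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{1ex}

[BK24]\, G. B\'erczi, F. Kirwan --- {\it Non-Reductive Geometric Invariant Theory and Hyperbolicity} --- Invent. Math. {\bf 235} (2024).

[Bro78]\, R. Brody --- {\it Compact Manifolds and Hyperbolicity} --- Trans. Amer. Math. Soc. {\bf 235} (1978).

[Brt17]\, D. Brotbek --- {\it On the Hyperbolicity of General Hypersurfaces} --- Publ. Math. IH\'ES {\bf 126} (2017).

[Cle86]\, H. Clemens --- {\it Curves on Generic Hypersurfaces} --- Ann. Sci. \'Ec. Norm. Sup. {\bf 19} (1986).

[Dem97a]\, J.-P. Demailly --- {\it Algebraic Criteria for Kobayashi Hyperbolic Projective Varieties and Jet Differentials} --- Proc. Sympos. Pure Math. {\bf 62}, Part 2 (1997).

[Dem97b]\, J.-P. Demailly --- {\it Complex Analytic and Differential Geometry} --- online book.

[Dem11]\, J.-P. Demailly --- {\it Holomorphic Morse Inequalities and the Green-Griffiths-Lang Conjecture} --- Pure Appl. Math. Q. {\bf 7} (2011).

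[Duv08]\, J. Duval --- {\it Sur le lemme de Brody} --- Invent. Math. {\bf 173} (2008).

[Ein88]\, L. Ein --- {\it Subvarieties of Generic Complete Intersections} --- Invent. Math. {\bf 94} (1988).

[Fla62]\, H. Flanders --- {\it On Spaces of Linear Transformations with Bounded Rank} --- J. London Math. Soc. {\bf 37} (1962).

[For17]\, F. Forstneri\v{c} --- {\it Hyperbolic Complex Contact Structures on $\C^{2n+1}$} --- J. Geom. Anal. {\bf 27} (2017).

[Gar07]\, J. B. Garnett --- {\it Bounded Analytic Functions} --- Grad. Texts in Math. {\bf 236}, Springer, 2007.

[Glu96]\, A. Glutsyuk --- {\it Hyperbolicity of the Leaves of a Generic One-Dimensional Holomorphic Foliation on a Nonsingular Projective Algebraic Variety} --- Proc. Steklov Inst. Math. {\bf 213} (1996).

[Gre89]\, M. Green --- {\it Restrictions of Linear Series to Hyperplanes, and Some Results of Macaulay and Gotzmann} --- Lecture Notes in Math. {\bf 1389}, Springer, 1989.

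[Har92]\, J. Harris --- {\it Algebraic Geometry: A First Course} --- Grad. Texts in Math. {\bf 133}, Springer, 1992.

[KHC26]\, {\it Kobayashi Hyperbolicity Conjecture} --- arXiv e-print 2612.13488.

[KP23]\, H. Kasuya, D. Popovici --- {\it Partially Hyperbolic Compact Complex Manifolds} --- arXiv e-print 2304.01697.

[Laz04]\, R. Lazarsfeld --- {\it Positivity in Algebraic Geometry I, II} --- Springer, 2004.

[LN94]\, A. Lins Neto --- {\it Simultaneous Uniformization for the Leaves of Projective Foliations by Curves} --- Bol. Soc. Brasil. Mat. {\bf 25} (1994).

[OAI26]\, OpenAI --- {\it Canonical Ampleness of Compact Hyperbolic K\"ahler Manifolds} --- preprint, September 2026.

[QT26]\, X. Qin, Y. Tian --- {\it Hyperbolicity, Canonical Ampleness, and Compact Complex Spaces of General Type} --- arXiv e-print 2611.41453.

[Siu15]\, Y.-T. Siu --- {\it Hyperbolicity of Generic High-Degree Hypersurfaces in Complex Projective Space} --- Invent. Math. {\bf 202} (2015).

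[Voi96]\, C. Voisin --- {\it On a Conjecture of Clemens on Rational Curves on Hypersurfaces} --- J. Differential Geom. {\bf 44} (1996).

[Yom83]\, Y. Yomdin --- {\it The Geometry of Critical and Near-Critical Values of Differentiable Mappings} --- Math. Ann. {\bf 264} (1983).

}

\end{document}
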